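# A complexity dichotomy for Holant\* problems on every finite domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a finite set of algebraic complex-valued constraint functions on a finite domain. We prove that $\mathrm{Holant}^*(\mathcal F)$, the Holant problem with unary functions freely available, is either computable in polynomial time or #P-hard even on planar graphs. The criterion is decidable. There is no restriction on domain size, arity or symmetry. Previous classifications of sets of functions covered domain size 2, and symmetric functions on domain size 3.

## 1. Introduction

A *signature* of arity $n$ on the domain $[q]$ is a function $[q]^n\to\overline{\mathbb Q}$. We identify it with a multilinear form on $\mathbb C^q$. An instance of $\mathrm{Holant}(\mathcal F)$ is a graph whose vertices carry signatures $f_v\in\mathcal F$, with the incident edges as arguments. The task is to compute
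$$Z=\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_{E(v)}).$$
In $\mathrm{Holant}^*(\mathcal F)$, all unary signatures are also allowed.

Valiant's holographic algorithms [1] showed that such sums can be easy for unexpected reasons. Seeking the full reach of these algorithms, Cai, Guo and Williams [2] showed how to recognize two large tractable classes when $q=2$. The underlying question is which sets $\mathcal F$ are tractable at all.

### Previous results

For $q=2$ the answer is known. Cai, Lu and Xia classified Holant\* [3]. Without free unaries, the symmetric case is due to Cai, Guo and Williams [4], the real case to Shao and Cai [5], and the complex case to Liu, Meng and Wang [6]. For arbitrary $q$, Cai and Chen [7] classified #CSP, where all equality signatures are free. Liu and Meng [8] proved that criterion decidable.

Without free equalities, much less is known for $q>2$. The Holant\* dichotomies cover the following cases.

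| Domain size | Signatures | Reference |
|---|---|---|
| 3 | one complex symmetric ternary signature | Cai, Lu, Xia [9] |
| 3 | sets of real symmetric signatures | Cai, Ihm [10] |
| 3 | sets of complex symmetric signatures | Cai, Ihm [11] |
| 4 | one $\{0,1\}$-valued symmetric ternary signature | Liu, Fan, Cai [12] |
| 4 | one real symmetric ternary signature | Li [13] |

There is also a Holant dichotomy for one symmetric ternary signature that is invariant under all permutations of the domain [14].

### The new result

A *slice* of $\mathcal F$ is obtained from some $f\in\mathcal F$ by fixing some arguments, possibly none, to arbitrary vectors and listing the rest in any order. Binary slices are $q\times q$ matrices. Let $S(\mathcal F)$ be the Zariski closure of the monoid generated by the binary slices and the scalar matrices.

A *plane* is a two-dimensional subspace. A plane $L\subseteq\mathbb C^q$ is *free* if
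$$L\otimes L=\operatorname{span}\{xy^{\mathsf T}:x,y\in L\}\subseteq S(\mathcal F).$$
A multilinear form is *concise* if fixing any one argument to a nonzero vector never gives the zero form.

**Definition.** $\mathcal F$ is *wild* if some ternary slice restricts to a concise form on a product $L_1\times L_2\times L_3$ of free planes. Otherwise $\mathcal F$ is *tame*.

**Theorem 1.** Let $\mathcal F$ be a finite set of signatures on any finite domain $[q]$.

1. If $\mathcal F$ is wild, there is a finite set $\mathcal U$ of rational unary signatures such that $\mathrm{Holant}(\mathcal F\cup\mathcal U)$ is #P-hard under polynomial-time Turing reductions, even on planar instances.
2. If $\mathcal F$ is tame, $\mathrm{Holant}^*(\mathcal F)$ is computable in deterministic polynomial time. The unary signatures may be part of the input, with entries in any fixed number field.
3. Given $q$ and $\mathcal F$, it is decidable which case holds.

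Thus every hard Holant\* problem contains a hard Boolean problem. Moreover, unless $\mathrm{FP}=\#\mathrm P$, neither matchgates nor any other planar method gives an additional tractable Holant\* problem on any domain. The theorem does not classify Holant problems without free unaries, and we give no complexity bound for the decision procedure.

One algorithm handles all tame sets. It first simplifies the instance locally and then looks for an *ideal*, a system of subspaces preserved by all vertex tensors. An ideal lowers the dimension of every edge. The main step, Theorem 9, shows that a simplified tame instance with no ideal has value zero or decomposes into closed wires. In the latter case its value is a product of traces.

**Sources of ideas.** Zariski closures of slice semigroups and groups appear in [11, 13]. Our use of ideals adapts Dieudonné's argument for algebras with an invariant form, and the isotropic case is related to the vanishing signatures of [4]. Compression by an idempotent of least rank is standard in semigroup theory. The transvection argument in Lemma 8 is in the spirit of McLaughlin's work.

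## 2. Preliminaries

Throughout, $k$ is an algebraically closed field of any characteristic, and vector spaces are finite-dimensional. Topological terms refer to the Zariski topology. *Generic* means lying in a suitable nonempty open subset of an irreducible variety. Conciseness is an open condition. For standard facts on algebraic groups, see [15].

A *family* is a multilinear map $u\mapsto\Phi(u)$, where $u$ is a finite list of vector variables. The closure of its image is irreducible.

Let $A$ be a subspace of $\bigotimes_{i\in I}U_i$, or a single tensor. Its *support* on $J\subseteq I$ is the least subspace $A_J$ with $A\subseteq A_J\otimes\bigotimes_{i\notin J}U_i$. A subspace *factors along* a partition of $I$ if it is a tensor product of subspaces, one for each block.

**Lemma 2.**

(a) If all values of a nonzero family in $U_1\otimes\dots\otimes U_m$ are pure tensors, then $\Phi(u)=\bigotimes_j\Phi_j(u^{(j)})$ for families $\Phi_j$ in disjoint lists of variables.

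(b) If $A\ne0$ factors along a partition, its support on $J$ factors along the induced partition of $J$. If $A$ factors along two partitions, it factors along their common refinement.

(c) A concise trilinear form on three planes has a nondegenerate slice on each pair of arguments.

*Proof.* (a) The tensor $\Phi$ is pure over the field of rational functions. By Gauss's lemma it is a tensor product of polynomial vectors. Factors of a multihomogeneous polynomial are multihomogeneous, and multidegrees add. Hence each vector variable occurs, linearly, in exactly one factor.

(b) Supports of a tensor product are computed factor by factor. For the second assertion, apply the first to each block of one partition.

(c) Otherwise those slices form a family of pure tensors. By (a), the form is a linear form times a bilinear form, which is not concise. ∎

**Lemma 3.** Let $M\subseteq\operatorname{End}(V)$ be a closed semigroup.

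(a) If $x\in M$ and $\operatorname{rank}x^2=\operatorname{rank}x$, then $M$ contains the projection onto $\operatorname{im}x$ along $\ker x$. It also contains the inverse of $x$ on $\operatorname{im}x$, extended by zero on $\ker x$.

(b) Suppose a family $\gamma$ takes values in $M$ and $\gamma(u^0)$ is invertible. For generic $u$, the operator $\gamma(u^0)^{-1}\gamma(u)$ is a product of operators $B$ whose *pencil* $k1+kB$ lies in $M$.

*Proof.* (a) A nonempty closed subsemigroup of $\mathrm{GL}(\operatorname{im}x)$ is a subgroup [16].

(b) Change $u^0$ to $u$ one variable at a time, obtaining values $\gamma_0,\dots,\gamma_s$. For generic $u$ they are all invertible. Linearity gives $k\gamma_{i-1}+k\gamma_i\subseteq M$. Multiply by $\gamma_{i-1}^{-1}\in M$. ∎

## 3. Hardness

In this section $k=\overline{\mathbb Q}$. The variety $S=S(\mathcal F)$ is defined over a number field and wildness is a first-order statement about it, so this change of field is harmless.

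Let $\Sigma$ be the monoid generated by the scalar $2$ and the binary slices whose fixed vectors are rational. It is dense in $S$ and closed under transposition. For finite $\mathcal A\subseteq\Sigma$, let $S_{\mathcal A}$ be the closure of the semigroup generated by $\mathcal A$.

A *tripod* is a form $t_0(A_1\cdot,A_2\cdot,A_3\cdot)$, where $A_i\in\Sigma$ and $t_0$ is a ternary slice with rational fixed vectors. Up to known nonzero scalars, tripods and members of $\Sigma$ are realized by tree-shaped, hence planar, gadgets over $\mathcal F$ and rational unaries.

**Lemma 4.** $\mathcal F$ is wild if and only if there are a finite $\mathcal A\subseteq\Sigma$, a plane $L$ with $L\otimes L\subseteq S_{\mathcal A}$, and a tripod that is concise on $L\times L\times L$.

*Proof.* Given such data, the planes $A_iL$ are free and show that $\mathcal F$ is wild.

Conversely, let $t_0$ be concise on free planes $L_1,L_2,L_3$, and put $L=L_1$. For $i=2,3$, compose a slice that is nondegenerate on $L_1\times L_i$ with a rank-two element of $L_i\otimes L_i$. This gives a member of $S$ mapping $L$ onto $L_i$. By density, some tripod $t$ is concise on $L$. Some slice $b\in S$ of $t$ is nondegenerate on $L$. Hence $E=(L\otimes L)b\subseteq S$ is a copy of $\operatorname{End}(L)$, whose identity $e$ is a projection onto $L$.

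It remains to pass to finitely many generators. Let $S_{\rm fin}=\bigcup_{\mathcal A}S_{\mathcal A}$. Call $x\in S$ *live* if $esxs'e$ has rank two for some $s,s'\in S$. This is an open condition, and the identity is live. Choose a live $x\in S_{\rm fin}$ of least rank.

The product $xyx$ is live for $y=s'es$, hence for some $y\in\Sigma$. For this $y$, minimality gives $\operatorname{rank}xyx=\operatorname{rank}x$. Lemma 3(a), applied to $xy$, gives a projection $\varepsilon\in S_{\rm fin}$ onto $\operatorname{im}x$. It is live because $\varepsilon x=x$.

Let $\Gamma$ be the set of live elements of $\varepsilon\Sigma\varepsilon$. By minimality they are invertible on $\operatorname{im}\varepsilon$. They are all defined over one number field $K'$.

We claim that a finite subset of $\Gamma$ generates a dense subgroup of the group $\langle\Gamma\rangle$. Choose a finite subset generating a group whose closure has maximal dimension, and let $H$ be the identity component of that closure. Every larger finite subset gives the same $H$. So $\langle\Gamma\rangle$ normalizes $H$ and is torsion modulo $H$. Its image modulo $H$ is a torsion linear group over $K'$, hence finite by the theorems of Schur and Burnside. Adding finitely many more elements of $\Gamma$ proves the claim.

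Consequently some $S_{\mathcal A}$ contains $\Gamma$. By density it contains every live element of $\varepsilon S\varepsilon$.

Choose $s,s'$ with $\operatorname{rank}(es\varepsilon s'e)=2$. Put $E'=\varepsilon s'Es\varepsilon$ and $e'=\varepsilon s'es\varepsilon$. Generic elements of $E'$ are live, so $E'\subseteq S_{\mathcal A}$. Consider two open conditions on $\sigma,\beta\in S$:

- $L'=\sigma\varepsilon s'L$ is a plane on which $t$ is concise;
- $\sigma e'\beta(\sigma e')^{\mathsf T}$ has rank two.

They hold for $\sigma=es$ and $\beta=s'\beta_0s'^{\mathsf T}$, where $\beta_0\in L\otimes L$ has rank two. So they hold for some $\sigma,\beta\in\Sigma$. Then $L'\otimes L'=\sigma E'\beta(\sigma e')^{\mathsf T}$. Add $\sigma$ and $\beta$ to $\mathcal A$ and close $\mathcal A$ under transposition. The plane $L'$ is as required. ∎

**Lemma 5.** Suppose the members of $\mathcal A$ are realized, up to nonzero scalars, by planar gadgets over a finite set $\mathcal G$. For $B\in S_{\mathcal A}$, planar $\mathrm{Holant}(\mathcal G\cup\{B\})$ reduces to planar $\mathrm{Holant}(\mathcal G)$.

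*Proof.* If $B$ occurs $n$ times, the value is a linear function of the vector $\nu(B)$ of degree-$n$ monomials in its entries. This vector has length at most $(n+1)^{q^2}$. Since $B\in S_{\mathcal A}$, it lies in the span of the vectors $\nu(w)$, where $w$ ranges over products of members of $\mathcal A$.

For each $A\in\mathcal A$, the vector $\nu(Aw)$ is a linear function of $\nu(w)$. A breadth-first search that retains a word only when it increases the span therefore finds a basis consisting of words of polynomial length. Substitute each such word for $B$, query the oracle, and take the appropriate linear combination. All numbers have polynomial bit length. ∎

**Proof of Theorem 1(1).** Take $L$ and $t$ from Lemma 4, and let $\mathcal U$ contain the unaries used in $\mathcal A$ and $t$. By Lemma 5, we can evaluate planar cubic networks with $t|_L$ at the vertices and any fixed finite collection of elements of $L\otimes L$ on the edges.

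After independent changes of basis in its three arguments, a concise $2\times2\times2$ tensor is ternary Equality or Exact-One [17]. These changes of basis can be absorbed into the edges. A triangle of Exact-One signatures gives odd parity, which is equivalent to Equality because it equals
$$\tfrac12\big((1,1)^{\otimes3}-(1,-1)^{\otimes3}\big).$$
So in both cases we obtain ternary Equality with arbitrary binary signatures on the edges. Using OR on the edges counts vertex covers of planar cubic graphs, which is #P-hard [18]. ∎

## 4. Networks and their simplification

A *network* $N$ is a finite graph, with loops and parallel edges allowed, carrying the following data. Each half-edge $h$ has a space $V_h$, and its mate $\bar h$ has the dual space $V_{\bar h}=V_h^*$. Each vertex $v$ has a multilinear form $f_v$ on the spaces of its half-edges. Contracting all edges gives the value $Z(N)$.

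### 4.1 Tame networks

Our simplifications create new edges, on which arbitrary unaries need not be available. We therefore define tameness using only vectors produced far away.

Put $D_h^0=V_h$. If $w$ is the vertex of $\bar h$, let $D_h^{d+1}$ consist of the scalar multiples of the vectors
$$f_w\big(\,\cdot\,,(x_g)_g\big)\in V_{\bar h}^*=V_h,\qquad x_g\in D_g^d,$$
where $g$ runs over the other half-edges at $w$. These sets decrease with $d$. If all vertex forms are concise, $D_h^d$ spans $V_h$.

A *tree over $N$* is a finite nonempty tree built from copies of vertices, in which each edge joins a copy of some $h$ to a copy of $\bar h$. Its unjoined half-edges are its *legs*. Contraction gives a form with one argument for each leg.

A *$d$-gadget* is a scalar multiple of a form obtained by feeding vectors from the sets $D^d_h$ into some legs of a tree. We count those vectors themselves as gadgets too. For each list of legs, take the closure of the set of $d$-gadgets, and call the resulting collection $\mathcal C^d$. It is closed under joining two members along one edge. We regard binary members as bilinear forms, linear maps or elements of $V_h\otimes V_g$, as convenient.

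A *witness* in $\mathcal C^d$ consists of a plane $L\subseteq V_h$ with $L\otimes L\subseteq\mathcal C^d$, together with a bilinear form $b$ and a trilinear form $t$ on $V_h$ that lie in $\mathcal C^d$ and are concise on $L$. The network is *tame* if, for some $d$, there is no witness in $\mathcal C^d$.

For any witness, $(L\otimes L)b$ contains a projection onto $L$. Openness therefore gives:

> **(O)** In a witness, $b$ and $t$ may be taken to be gadgets, and there is a gadget $\sigma:V_h\to V_h$ such that $\sigma L$ is a plane on which $b$ and $t$ are concise.

**Lemma 6.** Tameness is preserved by:

(a) passing to a connected component;

(b) contracting a non-loop edge, and the reverse operation;

(c) deleting a one-dimensional edge, by feeding dual basis vectors into its ends, when all vertex forms are concise.

*Proof.* Part (a) is clear. In (c), each $D^d$ on the deleted edge is the whole line, so every new $d$-gadget is an old one.

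For (b), let $e$ be the edge. For $h$ outside $e$, induction gives
$$D_h^{2d}(N)\subseteq D_h^d(N/e)\subseteq D_h^d(N).$$
Hence every $d$-gadget of $N/e$ is a $d$-gadget of $N$. Conversely, a $(2d+1)$-gadget of $N$ with no leg on $e$ is a $d$-gadget of $N/e$: expand by one vertex each vector fed into $e$.

It remains to move a witness of $N$ off $e$. Take $\sigma$ from (O). Since $e$ is not a loop, the path between the two legs of $\sigma$ uses another edge. Cut there to write $\sigma=\sigma_2\sigma_1$. The plane $\sigma_1L$, with the pullbacks of $b$ and $t$ by $\sigma_2$, is a witness on that edge. ∎

A tensor *splits at* a leg if its support on the other legs factors along a partition into two nonempty blocks. A network is *reduced* if:

- it is connected and has minimum degree at least three;
- every edge has dimension at least two;
- every vertex form is concise and splits at no leg.

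### 4.2 Ideals

Let $N$ be reduced. For distinct half-edges $h,g$ at a vertex $v$, fixing all other arguments of $f_v$ gives a map $V_h\to V_{\bar g}$, called a *turn*.

Every half-edge can be reached from every other by steps $h\to\bar g$ of this kind. Indeed, the uniform random walk along these steps is doubly stochastic, so its weak components are strongly connected. Since degrees are at least three, all half-edges at a vertex and their mates lie in one weak component.

An *ideal* is a system of subspaces $I_h\subseteq V_h$ preserved by all turns. Let $I_h^\perp\subseteq V_h$ be the annihilator of $I_{\bar h}$. The ideal condition says exactly that
$$f_v\text{ vanishes whenever one argument is in }I\text{ and another is in }I^\perp.\tag{1}$$
So $I^\perp$ is also an ideal. By conciseness and reachability, a nonzero ideal is nonzero at every half-edge. Dually, a proper ideal is proper at every half-edge.

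By (1), the vertex forms induce a network $N_I$ on the spaces $I_h/(I_h\cap I_h^\perp)$.

**Lemma 7.** Let $N$ be reduced and tame, let $I$ be a nonzero proper ideal, and put $J=I\cap I^\perp$. Then
$$Z(N)=\begin{cases}Z(N_I)+Z(N_{I^\perp})&\text{if }J=0,\\ Z(N_{J^\perp})&\text{if }J\ne0.\end{cases}$$
The networks on the right are tame and have smaller dimension than $N$ on every edge.

*Proof.* If $J=0$, counting dimensions at $h$ and $\bar h$ gives $V_h=I_h\oplus I_h^\perp$. Expand $Z(N)$ in these summands. By (1) and connectedness, only the two terms that use the same ideal everywhere survive.

If $J\ne0$, then $J\subseteq J^\perp$. Choose decompositions
$$V_h=V_h^{1}\oplus V_h^0\oplus V_h^{-1},\qquad V_h^1=J_h,\qquad V_h^1\oplus V_h^0=J_h^\perp,$$
with $V_{\bar h}^{i}$ dual to $V_h^{-i}$. Call $i$ the weight of the summand. In a nonzero term of the expansion, the weights on each edge sum to zero.

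By (1), if one argument of a vertex has weight $1$, all its other arguments have weight $-1$. Degrees are at least three, so each vertex has total weight at most zero, with equality only if all its weights are zero. Only the all-zero term survives, and it equals $Z(N_{J^\perp})$.

Dimensions drop because the ideals used are proper. It remains to show that $N_I$ is tame for every ideal $I$.

Suppose $N_I$ has a witness $(L,b,t)$ in $\mathcal C^d(N_I)$, with $b,t,\sigma$ as in (O). Every $d$-gadget of $N_I$ lifts to a $d$-gadget of $N$ by lifting the vectors at its leaves into $I$. On arguments from $I$, the lift induces the original gadget.

Each vertex on the path of the lift $\tilde\sigma$ has a third argument in $I$. So $\tilde\sigma$ maps $V_h$ into $I_h$ and kills $I_h^\perp$. It therefore induces a linear map
$$\lambda:I_h/(I_h\cap I_h^\perp)\longrightarrow I_h$$
lifting $\sigma$. For each gadget $\beta$ of $N_I$ with two legs $\bar h$, the tensor $(\lambda\otimes\lambda)\beta=\tilde\sigma\tilde\beta\tilde\sigma^{\mathsf T}$ is a gadget of $N$. By continuity, $\lambda L\otimes\lambda L\subseteq\mathcal C^d(N)$. The lifts of $b$ and $t$ are concise on $\lambda L$, so $\mathcal C^d(N)$ has a witness. ∎

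## 5. Monoids generated by pencils

The next lemma supplies the planes from which witnesses are built.

**Lemma 8.** Let $\dim U\ge2$. Let $\mathcal P$ be a set of non-scalar operators that generates the algebra $\operatorname{End}(U)$, and suppose the graph joining noncommuting members of $\mathcal P$ is connected. Let $M$ be the closure of the monoid generated by the pencils $k1+kB$, $B\in\mathcal P$.

Then $M$ spans $\operatorname{End}(U)$ and is the closure of the image of a family that takes the value $1$. Moreover:

(a) For planes $L\subseteq U$ and $L'\subseteq U^*$, the pairing of $\gamma L$ with $L'$ is nondegenerate for generic $\gamma\in M$.

(b) There are planes $\Lambda\subseteq U$ and $\Lambda'\subseteq U^*$ with $\Lambda\otimes\Lambda'\subseteq M$.

*Proof.* The span of $M$ is the algebra generated by $\mathcal P$. Choose a family $\gamma(u)=\prod_i(s_i1+t_iB_i)$, with vector variables $(s_i,t_i)$, whose image closure has maximal dimension. Multiplying by another pencil cannot enlarge this irreducible closure, so it equals $M$.

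(a) Suppose the pairing is always degenerate. Consider the nonzero form
$$F(\varphi,u,u',u'',x)=\varphi\big(\gamma(u)\gamma(u')\gamma(u'')x\big),\qquad \varphi\in L',\ x\in L.$$
It always has rank at most one in $(\varphi,x)$. By Lemma 2(a), $F=F_1F_2$ in disjoint variables, with $\varphi$ in $F_1$ and $x$ in $F_2$.

The vectors $\gamma(u'')x$ span $U$, and the functionals $\varphi\gamma(u)$ span $U^*$. The support of $F$ on $(u'',x)$ is therefore a copy of $U^*$, and it factors by Lemma 2(b). This gives $U=U_1\otimes U_2$, such that $\gamma(u'')x$ is a pure tensor whose first factor does not depend on $x$. Taking $\gamma(u'')=1$ shows that $\dim U_2\ge2$. In the same way, the support on $(\varphi,u)$ gives $U=U_1'\otimes U_2'$ with $\dim U_1'\ge2$.

The identity $F=F_1F_2$ now says that each $\gamma(u')$ is a tensor product of maps $U_1\to U_1'$ and $U_2\to U_2'$. Taking $\gamma(u')=1$ identifies the two decompositions. Thus all members of $M$ are pure tensors for one nontrivial decomposition of $U$.

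By Lemma 2(a), each pencil acts on just one factor. By connectedness, all pencils act on the same factor. Then they cannot generate $\operatorname{End}(U)$, a contradiction.

(b) Let $\rho$ be the least rank greater than one in $M$, attained by $x$. By (a), $x\gamma x$ has rank at least two, hence rank $\rho$, for generic $\gamma$. Lemma 3(a), applied to $x\gamma$, gives a projection $\varepsilon\in M$ of rank $\rho$.

Put $U'=\varepsilon U$ and $M'=\varepsilon M\varepsilon$. This is a closed monoid on $U'$. It spans $\operatorname{End}(U')$ and is the closure of the image of a family. Its singular members have rank at most one. Its group of units $G$ is connected, contains the nonzero scalars, and acts irreducibly.

If $\rho=2$, then $G$ is not solvable, by the Lie–Kolchin theorem. Connected groups of dimension at most two are solvable, so $G/k^*$ has dimension three. Hence $M'=\operatorname{End}(U')$, which proves (b).

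Suppose $\rho\ge3$. We derive a contradiction by finding an element of rank two in $M'$.

By Lemma 3(b), $M'$ contains a pencil with $B$ non-scalar. For each eigenvalue $\mu$, the operator $B-\mu$ has rank one. Two hyperplanes in $U'$ meet nontrivially, so there is only one eigenvalue. Therefore the set
$$\mathcal N=\{\,n:\operatorname{rank}n=1,\ n^2=0,\ k1+kn\subseteq M'\,\}$$
is nonempty. It is closed in projective space and stable under conjugation by $G$.

Take $v\otimes\varphi\in\mathcal N$ and let $X=\overline{Gv}$. This set is irreducible and spans $U'$, so $\varphi$ is nonzero on a dense subset of it. Applying the operators $1+s\,v\otimes\varphi$ gives $X+kv\subseteq X$. The same holds for every translate of $v$ under $G$, so $X=U'$. The map from the projectivization of $\mathcal N$ that sends $n$ to its image line thus has closed and dense image. Hence **every line is the image of a member of $\mathcal N$**.

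If $n,n'\in\mathcal N$ and $nn'=0$, then $(1+sn)(1+sn')=1+s(n+n')$. So the pencil of $n+n'$ lies in $M'$, and $n+n'$ must have rank at most one.

Take $v_1\otimes\varphi_1\in\mathcal N$. Choose $v_2\in\ker\varphi_1$ independent of $v_1$, and take $v_2\otimes\varphi_2\in\mathcal N$. The preceding paragraph forces $\varphi_2$ to be proportional to $\varphi_1$. It also shows that $v\otimes\varphi_1\in\mathcal N$ for all nonzero $v\in\langle v_1,v_2\rangle$.

Finally take $v_3\otimes\varphi_3\in\mathcal N$ with $\varphi_1(v_3)\ne0$, and choose a nonzero $v\in\langle v_1,v_2\rangle$ with $\varphi_3(v)=0$. The product $(v_3\otimes\varphi_3)(v\otimes\varphi_1)$ is zero. The vectors $v_3,v$ are independent, and so are $\varphi_3,\varphi_1$, since $\varphi_3(v_3)=0$. The sum therefore has rank two, a contradiction. ∎

## 6. The structure theorem

A *wire network* is a network in which each $V_h$ is a tensor product of spaces of dimension at least two, called *strands*, such that:

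- each edge pairing is a product of pairings between strands;
- each $f_v$ is a product of nondegenerate pairings between strands belonging to different half-edges.

The strands link up into closed wires, and the value is a product of traces, one for each wire. An example of such a vertex form is $\operatorname{tr}(xyz)$ on square matrices.

**Theorem 9.** Let $N$ be a reduced tame network with no nonzero proper ideal. Then $Z(N)=0$ or $N$ is a wire network.

We first record what reducedness says about trees. An *output* of a tree at a leg is the vector obtained by feeding arbitrary vectors into all other legs.

**Lemma 10.** The tensor of a tree over a reduced network is concise and splits at no leg. In particular, it is not a product of tensors on disjoint nonempty sets of legs. Its outputs at a leg are not all pure for any nontrivial tensor decomposition of the output space.

*Proof.* The flattening at any leg is a composition of tensor products of injective maps. This gives conciseness.

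Suppose the tensor splits at $h$, and take a smallest such tree. It has at least two vertices. Choose a leaf vertex $w$ of the tree that does not carry $h$. By conciseness, the support of the whole tensor on the legs at $w$ equals the support of $f_w$ on those legs. Since $f_w$ does not split, Lemma 2(b) puts all these legs in one block. Applying a left inverse of the flattening of $f_w$ removes $w$ and leaves a smaller tree that splits at $h$. This is a contradiction.

A product decomposition would give a split at a leg in a factor having at least two legs. If all outputs at a leg were pure, Lemma 2(a) would give a split at that leg; both factors would involve variables, because the outputs span. ∎

We now prove Theorem 9. Fix $d$ such that $\mathcal C=\mathcal C^d$ has no witness.

### Step 1. Compression to the least generic rank

Each $D_h^d$ is the image of a family, given by the complete tree of depth $d$. A *chain* from $h$ to $g$ is a family of maps $V_h\to V_g$ obtained from a tree by keeping two legs and feeding all others independently from the sets $D^d$.

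Chains take values in $\mathcal C$ and exist between any two half-edges. They can be transposed and composed, always with independent variables. By Lemmas 2(a) and 10, each chain has generic rank at least two, and the images of its values span its target.

Let $r\ge2$ be the least generic rank of a chain. Fix a half-edge $o$ and a chain $P$ from $o$ to $o$ of generic rank $r$. Every composite of chains that includes $P$ has generic rank exactly $r$.

Choose generic $u_0,u_1$. Both $P(u_0)P(u_1)$ and $P(u_1)P(u_0)$ have rank $r$, so the square of the former has rank $r$. By Lemma 3(a), $\mathcal C$ contains the projection $\varepsilon$ onto
$$W=\operatorname{im}P(u_0)$$
along $\ker P(u_1)$. We use $\varepsilon$ to regard forms and operators on $W$ as forms and operators on $V_o$.

For generic $u$, the product $P(u_1)P(u)P(u_0)$ has rank $r$. Hence $\varepsilon P(u)\varepsilon$ is invertible on $W$, and
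$$R(u)=(\varepsilon P(u)\varepsilon)^{-1}\varepsilon P(u):V_o\to W$$
is a surjection in $\mathcal C$. It is the projection along $\ker P(u)$, so $P(u)=P(u)R(u)$.

For each $h$, let $A_h$ be $P$ followed by a chain from $o$ to $h$, and put $\iota_h(u)=A_h(u)|_W$. For generic $u$, the map $\iota_h(u)$ is injective and
$$A_h(u)=\iota_h(u)R(u).\tag{2}$$
Here $R$ uses the variables belonging to $P$. In particular, the spaces $\iota_h(u)W$ span $V_h$.

Let $c$ be an edge pairing or a chain, regarded as a bilinear form on $V_h\times V_g$. We call $c(\iota_h\cdot,\iota_g\cdot)$, with independent variables throughout, a *basic family*. Its values are forms on $W$ in $\mathcal C$. It is generically nondegenerate, by (2) and because $c(A_h\cdot,A_g\cdot)$ has generic rank $r$.

### Step 2. The algebra of pencils

Let $M=\mathcal C\cap\operatorname{End}(W)$ and $\mathcal P=\{B:k1+kB\subseteq M\}$. Let $M^\circ$ be the closure of the monoid generated by $\mathcal P$, and let $\mathbb A$ be the algebra generated by $\mathcal P$.

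There is a nondegenerate element $\beta\in W\otimes W$ in $\mathcal C$: take a chain $Q$ from $\bar o$ to $o$, and apply $\varepsilon\otimes\varepsilon$ to a generic value of $PQP^{\mathsf T}$. If $b\in\mathcal C$ is a nondegenerate form on $W$, Lemma 3(a) then gives
$$b^{-1}=(\beta b)^{-1}\beta\in\mathcal C.\tag{3}$$
Consequently, taking adjoints with respect to $b$ preserves $M$, $\mathcal P$ and $\mathbb A$. Together with Lemma 3(b), equation (3) also gives:

> **(★)** If a family of forms on $W$ lies in $\mathcal C$ and has a nondegenerate value $b_0$, then every value is $b_0(\cdot,\gamma\,\cdot)$ for some $\gamma\in M^\circ$.

**The algebra $\mathbb A$ is semisimple.** Suppose its radical $\mathfrak r$ is nonzero. Then $U=\{w:\mathfrak rw=0\}$ and $\mathfrak rW$ are both nonzero. Adjoints preserve $\mathfrak r$, so by (★) every basic family vanishes on $U\times\mathfrak rW$.

Consider the ideal generated by the spaces $\iota_o(u)U$. It is nonzero. Since the sets $D^d$ span, every product of turns is a linear combination of values of a chain. Hence the component of this ideal at $o$ is annihilated by all the spaces $\iota_{\bar o}(u')\mathfrak rW$. The ideal is proper, a contradiction.

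**If $\mathbb A$ is not simple, then $Z(N)=0$.** Write $W=\bigoplus_iW^i$ for the isotypic decomposition. Adjoints permute the primitive central idempotents. By (★), each basic family therefore pairs $W^i$ only with $W^{\pi(i)}$, for a permutation $\pi$ depending only on the family.

Let $V_h^i$ be the span of the spaces $\iota_h(u)W^i$. These subspaces are nonzero and together span $V_h$. The edge pairing matches them bijectively with the subspaces at $\bar h$ and vanishes on unmatched pairs. Since it is nondegenerate, $V_h=\bigoplus_iV_h^i$.

Now use the chains consisting of one vertex $v$. For any two half-edges at $v$, they give a bijection between the summands such that $f_v$ vanishes on unmatched pairs, whatever its other arguments are.

Expand $Z(N)$ by choosing one summand at each half-edge. In a nonzero term the choices would respect all these bijections, and so would form a nonzero proper ideal. Hence $Z(N)=0$.

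**From now on, assume $\mathbb A$ is simple.** Divide the non-scalar members of $\mathcal P$ into the connected components of their noncommutation graph. The components generate mutually commuting subalgebras, which together generate $\mathbb A$. The radical of any one of them generates a nilpotent ideal of $\mathbb A$, and its center is central in $\mathbb A$. So each is a full matrix algebra, and
$$W=W_0\otimes W_1\otimes\dots\otimes W_m,$$
where the $j$th component generates $\operatorname{End}(W_j)$ for $j\ge1$, and $\mathbb A$ acts trivially on $W_0$.

Lemma 8 applies to each component and gives a monoid $M_j$ with planes $\Lambda_j,\Lambda_j'$. The monoid $M^\circ$ consists of the scalar multiples of the operators $1\otimes\gamma_1\otimes\dots\otimes\gamma_m$ with $\gamma_j\in M_j$.

The adjoint map of a nondegenerate form in $\mathcal C$ permutes the algebras $\operatorname{End}(W_j)$ and preserves $\operatorname{End}(W_0)$. A nondegenerate form is determined up to a scalar by its adjoint map. So, by the Skolem–Noether theorem and (★):

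> **(★★)** Every generically nondegenerate family of forms on $W$ in $\mathcal C$ consists of products of pairings $W_j\times W_{\pi(j)}\to k$. The permutation $\pi$ is constant on the family and fixes $0$. The pairing on $W_0$ is nondegenerate and constant on the family.

### Step 3. Compressed vertices are products of pairings

Fix a vertex $v$ and generic parameters $u_h$ for its half-edges. Define a form in $\mathcal C$, with arguments in $W$, by
$$T\big((x_h)_h\big)=f_v\big((\iota_h(u_h)x_h)_h\big).$$
Call each pair $(h,j)$ a *site*, and view $T$ as a tensor with one factor $W_j$ for each site. We show that $T$ is a product of pairings between sites on different legs.

Let $Y_h$ be the closure of $M^\circ R(u_h)D_o^d$. It is the closure of the image of a family. It lies in $\mathcal C$, spans $W$, and is stable under $M^\circ$.

For distinct legs $h,g$, let $T_{hg}(z)$ be the bilinear slice obtained by fixing each other argument $z_l\in Y_l$. These slices are generically nondegenerate. Indeed, by (2), taking $z_l\in R(u_l)D_o^d$ feeds leg $l$ of $f_v$ with $A_l(u_l)D_o^d$. Letting all parameters vary gives a basic family, and the $u_h$ were chosen generically.

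By (★★), every $T_{hg}(z)$ is a product of pairings along a fixed bijection between the sites of $h$ and those of $g$. We call corresponding sites *partners*.

Say that a site $\alpha$ on $h$ is *wired to $g$* if $T$ is the product of a nondegenerate pairing between $\alpha$ and its partner on $g$ with a form in the remaining sites. Since the sets $Y_l$ span, this holds whenever the pairing at $\alpha$ in $T_{hg}(z)$ is independent of generic $z$, up to a scalar.

In particular, $(h,0)$ is wired to every other leg. A site of dimension at least two cannot be wired to two legs: the two pairings would be distinct irreducible factors of $T$, both involving that site. As $v$ has at least three legs, $\dim W_0=1$. We discard this factor.

Let $X_j=\overline{M_j\Lambda_j}$. This is an irreducible cone spanning $W_j$. Since $\Lambda_j\otimes\Lambda_j'\subseteq M_j$, the monoid $M_j$ contains all operators
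$$x\otimes\varphi,\qquad x\in X_j,\quad\varphi\in\Lambda_j'M_j,\tag{4}$$
and the functionals occurring here span $W_j^*$. Applying tensor products of these operators shows that every $Y_h$ contains
$$X=\{x_1\otimes\dots\otimes x_m:x_j\in X_j\}.$$

Say that $\alpha$ *reaches* a leg $g$ if the form between $\alpha$ and its partner on $g$ has rank at least two when every other site is fixed to a generic point of its cone $X_j$.

**Claim A. No site reaches two legs.**

Suppose $\alpha_1$, on leg $h_1$, reaches $h_2$ and $h_3$. Let its partners there be $\alpha_2$ and $\alpha_3$. At each of these three sites choose a generic translate $\gamma\Lambda_j$ of the corresponding plane. Fix all other sites to generic points of their cones. This gives planes $L_1,L_2,L_3\subseteq X$, where $L_i$ varies only at $\alpha_i$. It also gives a ternary slice $t\in\mathcal C$ of $T$ on the legs $h_1,h_2,h_3$.

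Applying Lemma 8(a) twice shows that a bilinear form of rank at least two is nondegenerate on generic translates of two planes. So $t$ has a slice that is nondegenerate on $L_1\times L_2$, with third argument in $L_3$. Likewise it has one that is nondegenerate on $L_1\times L_3$, with the remaining argument in $L_2$. These are nonempty open conditions on our choices, so they hold together. Thus $t$ is concise on $L_1\times L_2\times L_3$.

By Lemma 2(c), for all $i\ne i'$ there is a slice $b_{ii'}\in\mathcal C$ of $t$, with fixed argument in the third plane, that is nondegenerate on $L_i\times L_{i'}$. In particular $\alpha_2$ and $\alpha_3$ are partners, since $b_{23}$ is one of the forms $T_{h_2h_3}(z)$.

We next show that
$$L_i\otimes L_{i'}\subseteq\mathcal C\qquad(i\ne i').\tag{5}$$
By (3), the inverse of a nondegenerate slice $T_{h_ih_{i'}}(z)$ lies in $\mathcal C$. It is a product of nondegenerate two-tensors, one of them on the sites $\alpha_i,\alpha_{i'}$. Apply a member of $M^\circ$ to each side, chosen as follows.

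At the other sites, use operators (4) onto the chosen fixed points. Their functionals span, so the resulting scalar can be made nonzero. At $\alpha_i$ and $\alpha_{i'}$, use operators from $\gamma(\Lambda_j\otimes\Lambda_j')\gamma'$, with $\gamma$ as already chosen and $\gamma'$ generic. By Lemma 8(a), this gives a rank-two element of $L_i\otimes L_{i'}$. Varying the member of $\Lambda_j\otimes\Lambda_j'$ gives all of (5).

Now
$$L_1\otimes L_1=(L_1\otimes L_2)\,b_{23}\,(L_3\otimes L_1)\subseteq\mathcal C.$$
Joining $b_{13}$ to a rank-two element of $L_3\otimes L_2$ gives a member of $\mathcal C$ mapping $L_1$ onto $L_2$. Similarly, one maps $L_1$ onto $L_3$. Pulling back $b_{12}$ and $t$ by these maps gives forms that are concise on $L_1$. This is a witness, a contradiction.

**Claim B. If a site $\alpha$ on $h$ reaches no leg other than possibly $g$, then it is wired to $g$.**

Fix all sites except $\alpha$ to generic points of their cones. We obtain a nonzero linear functional $\Phi$ at $\alpha$.

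Let $l\notin\{h,g\}$. The slice $T_{hl}(z)$ is a product of pairings, and its pairing at $\alpha$ has rank one. Hence the line $k\Phi$ does not depend on the argument at $l$. It therefore depends only on the values fixed on $h$ and $g$. Keep those values generic and fixed. Since $X$ spans $W$, the functional $\Phi$ stays in this line for arbitrary arguments in $W$ on the other legs.

Now take two nondegenerate slices $T_{hg}(z)$ and $T_{hg}(z')$, with pairings $p,p'$ at $\alpha$. We have shown that $p(\cdot,y)$ and $p'(\cdot,y)$ are proportional for generic $y$ in the cone of the partner site. Thus generic points of that cone are eigenvectors of $p^{-1}p'$. The cone is irreducible and spans, so $p^{-1}p'$ is scalar. This proves Claim B.

By the two claims, every site is wired to another leg. Unique factorization shows that $T$ is a product of pairings along a perfect matching of the sites.

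There are finitely many matchings, and factoring along a given matching is a closed condition. The parameter space is irreducible. Hence one matching, joining sites on different legs, works for **all** parameters $(u_h)_h$, if degenerate pairings are allowed.

### Step 4. Undoing the compression

Let $\widehat V_h$ be the tensor product of $W_1,\dots,W_m$ and all the parameter spaces of $\iota_h$. The family $\iota_h$ defines a linear surjection $\widehat V_h\to V_h$, so $V_h^*\subseteq\widehat V_h^*$.

By Lemma 2(b), there is a finest partition $\Pi_h$ of these tensor factors along which $V_h^*$ factors. It gives
$$V_h=\bigotimes_{B\in\Pi_h}V_{h,B},$$
and the surjection is a tensor product of surjections onto the spaces $V_{h,B}$.

Suppose a block $B$ contains none of the $W_j$. Then every vector $\iota_h(u)w$ is pure for the decomposition into $V_{h,B}$ and the remaining factors. By (2) and continuity, so is every vector $A_h(u)x$. The remaining factors have total dimension at least $r\ge2$. Lemma 10 therefore forces $\dim V_{h,B}=1$.

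Pull $f_v$ back to the spaces $\widehat V_h$. By Step 3 and Lemma 2(a), the pullback is a product with one factor for each matched pair of sites, the parameter variables being distributed among these factors. By conciseness, its support on $\widehat V_h$ is $V_h^*$. So $\Pi_h$ refines the partition induced by this product. In particular, $W_1,\dots,W_m$ lie in different blocks.

Ignoring one-dimensional factors, we obtain $V_h=V_{h,1}\otimes\dots\otimes V_{h,m}$, and $f_v$ is a product of pairings between these spaces. The pairings are nondegenerate by conciseness.

The edge pairings give basic families, which are products by (★★). The same argument, with the same partitions $\Pi_h$, shows that each edge pairing is a product of pairings between the spaces $V_{h,j}$. Thus $N$ is a wire network. This proves Theorem 9. ∎

## 7. The algorithm

We work over finite fields, which avoids any growth of intermediate numbers, and then apply Chinese remaindering.

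**Proposition 11.** Fix $q$ and $C$. Let $N$ be a network over a finite field $\mathbb F$ that is tame over $\overline{\mathbb F}$. Suppose its edges have dimension at most $q$ and its vertex tensors have at most $C$ entries. Then $Z(N)$ is computable in time polynomial in the size of $N$ and in $|\mathbb F|$.

*Proof.* The algorithm has three phases.

**Phase 1: reduction.** Repeatedly apply the first applicable rule.

1. If a vertex tensor is zero, return zero. If a vertex is isolated, or has degree two and carries a loop, remove it and record its value as a factor.
2. If $f_v$ is not concise at $h$, factor it through the quotient of $V_h$ by its kernel at $h$. Absorb the quotient map into the other end of the edge.
3. Delete a one-dimensional edge.
4. Contract an edge at a vertex of degree two.
5. Suppose $f_v$ splits at $h$, with support $A'\otimes A''$ on the other legs. By conciseness, $V_h\cong A'\otimes A''$. Replace $v$ by two vertices carrying the inclusions of $A'$ and $A''$. Replace the edge of $h$ by two edges of dimensions $\dim A'$ and $\dim A''$.

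The rules preserve the value, and their conditions are rank conditions, unaffected by field extension. Rules 2 and 5 consist of expanding a vertex into a tree and then contracting a non-loop edge. So all rules preserve tameness by Lemma 6.

No rule increases the largest edge dimension, the largest tensor size, or the quantity
$$\Delta=\sum_{e}(\dim e-1).$$
Rules 2 and 4 decrease $\Delta$. Rule 5 does so too, unless one new edge is one-dimensional. In that case, together with Rule 3, it merely distributes the half-edges of one vertex between two vertices. This can happen at most $2\Delta$ times between decreases of $\Delta$. So the phase takes polynomially many steps.

Every remaining component is reduced. We treat the components separately.

**Phase 2: ideals.** Ideals are the submodules of $\bigoplus_hV_h$ for the algebra generated by the turns and the projections onto the summands.

If this module is irreducible over $\mathbb F$, its endomorphism ring is a finite field $\mathbb E$ acting on each $V_h$. Thus $[\mathbb E:\mathbb F]\le q$. The module is absolutely irreducible if $\mathbb E=\mathbb F$, and otherwise becomes reducible over $\mathbb E$. So a nonzero proper ideal exists over $\overline{\mathbb F}$ exactly when one exists over the extension of degree $q!$.

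Pass to that extension. For one half-edge $h$, compute by linear algebra the ideal generated by each nonzero vector of $V_h$. There are polynomially many vectors, and every nonzero ideal contains one. If a proper ideal is found, apply Lemma 7 and recurse.

**Phase 3: wires.** If there is no such ideal, Theorem 9 applies. It suffices to find a wire structure whenever one exists, and to return zero otherwise.

For distinct half-edges $h,g$ at $v$, let $E_{hg}$ consist of the operators $a$ on $V_h$ for which some operator $a'$ on $V_g$ satisfies
$$f_v(\dots,ax_h,\dots,x_g,\dots)=f_v(\dots,x_h,\dots,a'x_g,\dots).$$
This algebra and the map $a\mapsto a'$ are computable by linear algebra. For $g\ne l$, the algebras $E_{hg}$ and $E_{hl}$ commute: move the two operators to the legs $g$ and $l$, and use conciseness.

In a wire network, $E_{hg}$ contains the full operator algebra of the strands running from $h$ to $g$. By the commutation just proved, it is exactly that algebra.

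Represent a set of strands by its operator algebra. Intersections of sets correspond to intersections of algebras. A set is transported across an edge by transposition, and across a vertex by $a\mapsto a'$.

Start with the partitions of the strands given by the algebras $E_{hg}$. Refine them by these transports until they agree across every edge and vertex. There are at most $\log_2q$ blocks at each half-edge, so this takes polynomially many steps. Merging the strands in each final block gives a wire structure.

Its algebras are defined over the current finite field, and they split over that field by Wedderburn's theorem. Bases exhibiting the tensor decompositions can therefore be found by exhaustive search at each half-edge.

We run this procedure, checking at each stage that the algebras at every half-edge form a tensor decomposition, and checking the final factorizations. If a check fails, the network is not a wire network and we return zero. Otherwise we return the product of the traces.

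**Running time.** Every recursive call lowers the largest edge dimension, so the depth is at most $q$. The total of $\Delta$ over all subproblems at most doubles from one level to the next. All fields used have bounded degree over $\mathbb F$. The running time is polynomial. ∎

**Proof of Theorem 1(2).** Let $K=\mathbb Q(\theta)$, with $\theta$ an algebraic integer, contain the entries of $\mathcal F$ and of the input unaries. After scaling, all entries lie in $\mathbb Z[\theta]$.

Call a variety $Y$ of matrices a *certificate* if:

- it contains all binary slices and scalar matrices and is closed under multiplication;
- no ternary slice is concise on three planes with $L_i\otimes L_i\subseteq Y$.

Since $\mathcal F$ is tame, $S(\mathcal F)$ is a certificate. Fix defining equations for it over $\mathbb Z[\theta]$. Consider the statement that these equations define a certificate for every root $\theta$ of the minimal polynomial. It is a first-order sentence, true over $\mathbb C$. By the Lefschetz principle, it holds in every algebraically closed field of characteristic greater than a constant $p_0$.

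Reduce an instance modulo a maximal ideal of $\mathbb Z[\theta]$ over a prime $p>p_0$. The resulting network is tame with $d=0$. Indeed, its binary gadgets lie in the reduced certificate $Y$. Its ternary gadgets have the form $t_0(A_1\cdot,A_2\cdot,A_3\cdot)$, with $t_0$ a ternary slice and $A_i$ scalar multiples of products of binary slices. By (O), a witness on $L$ would give three planes $A_iL$ contradicting the certificate.

If $p$ does not divide the discriminant of the minimal polynomial, then $\mathbb Z[\theta]/(p)$ is a product of finite fields of bounded degree. Proposition 11 therefore computes $Z$ modulo $p$ in time polynomial in $p$ and the input size.

The coefficients of $Z\in\mathbb Z[\theta]$ have polynomial bit length. Polynomially many primes of polynomial magnitude suffice to recover them by Chinese remaindering. ∎

**Proof of Theorem 1(3).** We use the decidability of the theory of algebraically closed fields. We also use the theorem of Hrushovski, Ouaknine, Pouly and Worrell [19] that the Zariski closure of a finitely generated semigroup of rational matrices is computable. It extends to matrices over number fields by restriction of scalars.

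Run two searches in parallel. The first enumerates varieties defined over $\overline{\mathbb Q}$ and tests whether each is a certificate. It halts exactly when $\mathcal F$ is tame. The second enumerates finite sets $\mathcal A\subseteq\Sigma$ and tripods, computes $S_{\mathcal A}$, and tests the condition of Lemma 4. It halts exactly when $\mathcal F$ is wild. ∎
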